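# Local population regulation and the two-dimensional stepping stone model

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the stepping stone model every site is full at all times, and ancestral lineages are coalescing random walks. We consider planar populations whose density fluctuates and is held in check by local competition. Under three conditions, each involving at most two lineages, we couple the genealogy of any sample of polylogarithmic size to a stepping stone genealogy. We verify the conditions for the contact process at every supercritical birth rate. On the torus of side $L$, the genealogy of the whole population converges to Kingman's coalescent on the time scale $L^2\log L/(2\pi\sigma^2)$, where $\sigma^2$ is the diffusion constant of one lineage. On $\mathbb Z^2$, we obtain the exact asymptotics of the survival probability of a neutral mutant, and an exponential limit law for the size of its family.

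*AMS subject classifications.* 60K35, 92D10, 60K37.
*Key words.* Stepping stone model, contact process, Kingman's coalescent, local regulation.

## 1. Introduction

We ask which populations have the genealogy of the stepping stone model. The simplest version of that model has one individual at each site of $\mathbb Z^2$, or of the torus $\mathbb T_L$ of even side $L$. Individuals are replaced by offspring of their neighbors, so lineages traced into the past are coalescing random walks.

Suppose the walks have variance $\sigma^2$ per coordinate per unit time. On $\mathbb Z^2$ their density at time $t$ is asymptotic to $\log t/(2\pi\sigma^2t)$ [6]. On the torus their genealogy converges to Kingman's coalescent [12] on the time scale
$$t_L=\frac{L^2\log L}{2\pi\sigma^2};\tag{1.1}$$
see [7, 21]. Matsen and Wakeley [15] and Cox [8] studied migration ranges $M$ that grow with $L$, and [8] shows that the population mixes homogeneously exactly when $M^2/\log L\to\infty$. Mean field theorems for much more general graphs are in [11, 18].

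All of this work assumes that local population sizes never change. Felsenstein [10] pointed out that the assumption cannot simply be dropped, since unregulated planar populations form ever larger clumps. It is expected that local competition restores the stepping stone formulas, with effective parameters (see [1]). The obstacle to a proof is that lineages then move in a random environment which they share. They are neither Markovian nor independent.

Central limit theorems for one lineage are proved in [2, 3], and convergence to the Brownian web in one dimension in [5]. In two dimensions, the results we know of concern a pair of lineages. Neuhauser [17] proved clustering for the multitype contact process. The asymptotics of the pair coalescence time were found by Steiber [19] for oriented percolation, and by Birkner, Depperschmidt and Schlüter [4] for logistic branching random walks at high density. Here we determine the genealogy of the whole population.

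Our main example is the *contact process*. Each individual dies at rate 1 and sends offspring to each of the four neighboring sites at rate $\lambda$. An offspring survives only if the site is vacant. We assume $\lambda>\lambda_c$, the critical value for survival. On $\mathbb Z^2$ we use the stationary process whose law is the upper invariant measure. On $\mathbb T_L$, where extinction is eventually certain, we observe the process at time $L^4$ after a start with all sites occupied.

The theorems hold in the following setting. We measure time backward and call it *depth*. The *noise* is a family of i.i.d. variables $\omega(x,n)$, indexed by sites $x$ and depths $n=0,1,\dots$. Let $\mathcal F_n$ be generated by the noise at depths less than $n$.

A *population model* assigns to each $(x,m)$ a lineage $(X^{x,m}_n)_{n\ge m}$, which is a function of the noise at depths $\ge m$. If $(x,m)$ is *vacant*, the lineage is identically $\partial$. If it is *occupied*, then $X^{x,m}_m=x$ and $X^{x,m}_n$ is the site of its ancestor at depth $n$. When $X^{x,m}_n=y$, the lineages of $(x,m)$ and $(y,n)$ agree from depth $n$ on. The model is given on $\mathbb Z^2$, where it commutes with shifts in space and depth, and on each $\mathbb T_L$ up to depth $L^4$. We write $X^x=X^{x,0}$, and assume that on $\mathbb Z^2$
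$$\rho=P((0,0)\text{ is occupied})>0 .$$

Let $\ell$ be a large parameter, with $\ell=L$ on the torus, and put
$$h=\lceil(\log\ell)^2\rceil,\qquad \delta=\frac{\log\log\ell}{\log\ell},\qquad \Lambda_k=[-k,k]^2\cap\mathbb Z^2 .$$
A quantity is *negligible* if it is $O(\ell^{-b})$ for every $b$, uniformly in the remaining variables. An event is negligible if its probability is. Our conditions are as follows.

**(P1)** There is a constant $R$, and for each $\ell$ a function $\Phi$ of the noise in $\Lambda_{Rh}\times[0,2h)$ with values in $\Lambda_{Rh}\cup\{\partial\}$, such that
$$P\big(X^{x,m}_{m+h}\ne x+\Phi(\omega(x+\cdot,m+\cdot))\big)$$
is negligible. This holds on $\mathbb Z^2$, and on $\mathbb T_L$ for $m\le L^4/2$. Here $x+\partial=\partial$.

**(P2)** There is a $\sigma>0$ with the following property. For each $\ell$, the model on $\mathbb Z^2$ can be coupled with a standard planar Brownian motion $B$, independent of $\mathcal F_{2h}$, so that
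$$P\Big((0,0)\text{ occupied},\ \max_{n\le\ell^4}|X^0_n-\sigma B_n|>h^2\Big)$$
is negligible.

**(P3)** On $\mathbb Z^2$, if $E\in\mathcal F_{2h}$, $r\ge h$, $|x-y|\le r$ and $n\ge\ell^{1/4}$, then up to a negligible error
$$P\big(E,\ X^x_n\text{ and }X^y_n\text{ are distinct sites}\big)\le C\,\frac{\log r}{\log\ell}\,P(E).$$

**Proposition 1.1.** *The contact process satisfies (P1)–(P3) for every $\lambda>\lambda_c$. So does the nearest neighbor stepping stone model.*

Let $\mathcal G_m$ be generated by $\mathcal F_{m+2h}$ and any auxiliary randomness independent of the noise. Fix an integer $a\ge1$. A random set $A$ is *admissible at depth $m$* if it is $\mathcal G_m$-measurable, consists of at most $h^a$ sites of $\Lambda_{\ell^2}$ (or of $\mathbb T_L$), and contains a site vacant at depth $m$ only with negligible probability. By (P1), any sample of this size chosen by inspecting which of these sites are occupied agrees with an admissible set off a negligible event.

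Let $N_n(A)$ be the number of distinct ancestors of $A$ at depth $m+n$. Let $\tau(x,y)$ be the first $n$ for which $x,y\in A$ have the same ancestor at depth $m+n$. Primes denote the corresponding quantities for coalescing simple random walks of rate $2\sigma^2$.

**Theorem 1.2.** *Assume (P1)–(P3), and let $A$ be admissible at a depth $m\le\ell^3$. The population can be coupled with a system which, given $\mathcal G_m$, consists of coalescing simple random walks of rate $2\sigma^2$ started from $A$, so that the following holds. There is a random integer $\beta\ge0$, with $E\beta\le C\delta E|A|$ up to a negligible error, such that*
$$N'_{n+\sqrt\ell}(A)-\beta\le N_n(A)\le N'_{n-\sqrt\ell}(A)+\beta,\qquad \sqrt\ell\le n\le\ell^3 .\tag{1.2}$$
*On $\{\beta=0\}$,*
$$|\tau(x,y)\wedge\ell^3-\tau'(x,y)\wedge\ell^3|\le\sqrt\ell\qquad\text{for all }x,y\in A.\tag{1.3}$$

Thus a sample of size $o(\log\ell/\log\log\ell)$ has, with high probability, the tree of a stepping stone sample, up to errors of $\sqrt\ell$ in the coalescence times.

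Let $D_u$ be the number of blocks in Kingman's coalescent. It jumps from $j$ to $j-1$ at rate $\binom j2$, and starts from infinity unless stated otherwise. Let $\Theta$ be the time at which it reaches 1.

**Theorem 1.3.** *Assume (P1)–(P3), and let $L\to\infty$.*

*(a) For $k$ individuals sampled uniformly from the population on $\mathbb T_L$, the array of pair coalescence times, divided by $t_L$, converges in law to that of Kingman's $k$-coalescent.*

*(b) Let $N_n$ be the number of ancestors at depth $n$ of the whole population. The finite-dimensional distributions of $(N_{\lfloor ut_L\rfloor})_{u>0}$ converge to those of $(D_u)_{u>0}$. In particular, the depth of the most recent common ancestor, divided by $t_L$, converges in law to $\Theta$.*

*(c) Start the contact process on $\mathbb T_L$ with a different heritable type at each site. The time at which only one type remains, divided by $t_L$, converges in law to $\Theta$.*

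Our last result describes the fate of a neutral mutant. On $\mathbb Z^2$, let $\nu_t$ be the number of sites at depth 0 whose ancestor at depth $t$ is at the origin.

**Theorem 1.4.** *Assume (P1)–(P3). As $t\to\infty$ through the integers,*
$$P\big(\nu_t>0\mid(0,t)\text{ occupied}\big)\sim\frac{\log t}{2\pi\sigma^2\rho\,t}.$$
*Given $\nu_t>0$, the variable $\nu_t\log t/(2\pi\sigma^2\rho t)$ converges in law to an exponential variable with mean 1.*

**Remark 1.5.** The density $\rho$ does not appear in (1.1). Regulation affects the time scale only through the diffusion constant of a single lineage. Other limit theorems for finitely many walks also transfer through Theorem 1.2. For instance, by [9], $k$ individuals at mutual distances of order $t^{\alpha/2}$, $0<\alpha<1$, have in the limit $D_{\log(1/\alpha)}$ ancestors at depth $t$, where $D_0=k$.

**Remark 1.6.** We keep the migration range fixed, and we have no closed formula for $\sigma^2(\lambda)$. Theorems 1.2, 1.3(a,b) and 1.4 do not use monotonicity of the population dynamics, but Proposition 1.1 does. We have not verified (P1)–(P3) for the model of [4].

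The renewal construction used for Proposition 1.1 goes back to Kuczek [13] and Neuhauser [17]. Versions for two lineages, and their comparison with an independent pair, appear in [2, 4, 20]. The main new point is that no joint renewal structure for more than two lineages is needed. We remove a lineage as soon as it comes near another. The remaining lineages then use disjoint parts of the noise, and in two dimensions almost every removed lineage goes on to coalesce with the one it approached. Because $A$ may depend on the genealogy, (1.2) can be iterated, and this controls the whole population.

Section 2 collects some preliminary facts. Proposition 1.1 is proved in Section 3, and Theorems 1.2, 1.3 and 1.4 in Sections 4, 5 and 6. Constants $c,C$ may depend on the model and on $a$.

## 2. Preliminaries

We use three known results. In the first two, time has been rescaled so that the walks have rate $2\sigma^2$.

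**(F1)** (Bramson and Griffeath [6].) On $\mathbb Z^2$, $p_t:=P(\nu'_t>0)\sim\log t/(2\pi\sigma^2t)$. Given $\nu'_t>0$, the variable $p_t\nu'_t$ converges in law to an exponential variable with mean 1.

**(F2)** (Cox [7].) On $\mathbb T_L$, for $u>0$, $N'_{ut_L}(\mathbb T_L)\Rightarrow D_u$. Call a set *separated* if its sites are at mutual distance at least $L/(\log L)^{1/4}$. Uniformly over separated sets $A$ of fixed size $k$, $N'_{ut_L}(A)\Rightarrow D_u$ with $D_0=k$.

**(F3)** (Zaitsev [22].) Let $S_j$ be a random walk in $\mathbb R^d$ whose steps have a finite exponential moment. For each $n\ge2$, it can be coupled with a Gaussian walk $G_j$ having the same mean and covariance so that
$$P\Big(\max_{j\le n}|S_j-G_j|>C\log n+x\Big)\le Ce^{-cx},\qquad x\ge0 .$$

Condition (P1) allows us to replace lineages by exactly local objects. Define the *local chain* $Z^{x,m}_u$, for $u=0,h,2h,\dots$, by $Z_0=x$ and
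$$Z_{u+h}=Z_u+\Phi\big(\omega(Z_u+\cdot,\ m+u+\cdot)\big),$$
with $\partial$ absorbing. Note that $Z^{x,m}_u$ is $\mathcal F_{m+u+h}$-measurable. Let $s$ be the least multiple of $h$ with $s\ge\ell^{1/4}$.

**Lemma 2.1.** *Assume (P1)–(P3). The following hold on $\mathbb Z^2$ and on $\mathbb T_L$.*

*(a) Off a negligible event, $Z^{x,m}_u=X^{x,m}_{m+u}$ for all $x\in\Lambda_{\ell^4}$ and all $m\ge0$, $u\ge h$ with $m+u\le\ell^4/2$.*

*(b) Given $\mathcal G_m$, the chain $Z^{x,m}$ can be coupled with a standard Brownian motion so that the conditional probability of*
$$\Big\{Z_h\ne\partial,\ \max_{u\le3\ell^3}|Z_u-x-\sigma B_u|>h^2\Big\}$$
*has negligible mean. The distance to $\partial$ is taken to be infinite.*

*(c) If $E\in\mathcal G_m$, $h\le r\le s$ and $|x-y|\le r$, then up to a negligible error*
$$P\big(E,\ Z^{x,m}_s\text{ and }Z^{y,m}_s\text{ are distinct sites}\big)\le C\frac{\log r}{\log\ell}P(E).$$

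*Proof.* Part (a) is a union bound over polynomially many points. On $\mathbb Z^2$, parts (b) and (c) follow from (a), (P2) and (P3), since the noise at depths less than $m$ plays no role.

Two steps of a chain use overlapping ranges of depths only if they are consecutive, and then they use noise in a region of diameter $O(h)$. So a chain on the torus has the law of the projection of a chain on $\mathbb Z^2$, also conditionally on the nearby noise in its first $2h$ layers. This gives (b) on the torus. The event in (c) involves only noise within distance $O(s)=o(L)$ of $x$, so its conditional probability is the same function of that noise in both spaces. ∎

## 3. Proof of Proposition 1.1

We use the graphical construction, with death marks at rate 1 at each site and arrows at rate $\lambda$ between each ordered pair of neighbors. Let $\omega(x,n)$ record the death marks at $x$ and the arrows into $x$ at depths in $[n,n+1)$.

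A *dual path* moves into the past, avoids death marks, and may cross arrows backward. Let $\zeta(x,m)$ be the supremum of the durations of dual paths from $(x,m)$. On $\mathbb Z^2$, the point $(x,m)$ is occupied exactly when $\zeta(x,m)=\infty$. For every $\lambda>\lambda_c$,
$$P(u<\zeta(0,0)<\infty)\le Ce^{-cu}\tag{3.1}$$
by self-duality and [14, Part I, Theorem 2.30]. The usual path counting gives a constant $R_0$ with
$$P(\text{a dual path from }(0,0)\text{ of duration}\le u\text{ leaves }\Lambda_{R_0u})\le Ce^{-u}.\tag{3.2}$$

Let $\xi^n$ be the process started at depth $n$ with every site occupied. It contains the true population. The lineage of $(x,m)$ in $\xi^n$ is determined by the marks met by dual paths from $(x,m)$ up to depth $n$.

**Lemma 3.1.** *Let $\xi\subset\xi'$ be two populations that evolve with the same marks from depth $n$ to depth $m$. Suppose the lineage of $(x,m)$ in $\xi'$ ends at a site that is occupied in $\xi$ at depth $n$. Then it is also the lineage of $(x,m)$ in $\xi$.*

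*Proof.* Follow the lineage forward in time. Each birth along it is onto a site vacant in $\xi'$, hence vacant in $\xi$. By induction the parent is present in $\xi$, so the birth occurs in $\xi$ as well. There are no death marks on the lineage between births. ∎

*Proof of (P1).* Let $\Phi$ be the position at depth $h$ of the lineage of $(0,0)$ in $\xi^{2h}$. Put $\Phi=\partial$ if there is no such lineage, or if a dual path from $(0,0)$ leaves $\Lambda_{2R_0h}$ by depth $2h$.

If $\Phi=y\neq\partial$, then $\zeta(y,h)\ge h$. By (3.1) and a union bound over $y$, the point $(y,h)$ is then occupied, off a negligible event. Lemma 3.1 gives $X^0_h=y$. If $(0,0)$ is vacant in $\xi^{2h}$, it is vacant. With (3.2), this proves (P1) on $\mathbb Z^2$.

On the torus, (3.1) and (3.2) show that off a negligible event, every $(y,n)$ with integer $n\le L^4$ and $\zeta(y,n)\ge h$ has $\zeta(y,n)\ge2h$. Apply this repeatedly along a dual path. It follows that, off the same event,
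$$\zeta(y,n)\ge h\ \text{ implies that }(y,n)\text{ is occupied},\qquad n\le L^4 .\tag{3.3}$$
The preceding argument now applies. ∎

The rest of this section takes place on $\mathbb Z^2$.

**Lemma 3.2.** *Let $x,y$ be sites, possibly equal, and let $n\ge1$. There is a random integer $T\ge n$, finite exactly when $(x,0)$ and $(y,0)$ are both occupied, such that*
$$P(n+u<T<\infty)\le Ce^{-cu}.$$
*On $\{T=n'\}$ the two lineages up to depth $n'$ coincide with $\mathcal F_{n'}$-measurable paths. Given $\mathcal F_{n'}$ and $T=n'$, the deeper noise has its original law conditioned on the endpoints of these paths being occupied.*

*Proof.* Put $S_0=n$. Given $S_i$, call the ancestors at depth $S_i$ of $(x,0)$ and $(y,0)$ in $\xi^{S_i}$ the *candidates*. If one of them does not exist, stop and put $T=\infty$. If both have infinite dual paths, stop and put $T=S_i$. Otherwise let $S_{i+1}$ be the first integer depth by which all dual paths from one of the candidates have died.

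The $S_i$ are stopping times, and the candidates are $\mathcal F_{S_i}$-measurable. By Harris' inequality, two candidates both have infinite dual paths with conditional probability at least $\rho^2$. Together with (3.1), this gives a $c>0$ such that
$$E\big[e^{c(S_{i+1}-S_i)};\ \text{the procedure does not stop at }S_i\ \big|\ \mathcal F_{S_i}\big]\le1-\rho^2/2 .$$
So the depth at which the procedure stops exceeds $n$ by an amount with uniform exponential tails.

If $T<\infty$, Lemma 3.1 identifies the true lineages up to depth $T$ with those in $\xi^T$. If a candidate fails to exist, the corresponding site is vacant. Finally, $\{T=n'\}$ is the intersection of an event in $\mathcal F_{n'}$ with the event that the candidates at depth $n'$ are occupied. This proves the last assertion. ∎

*Proof of (P2).* Condition on $(0,0)$ being occupied, and apply Lemma 3.2 repeatedly with $x=y$ and $n=1$. This divides the lineage into i.i.d. cycles, with displacements $Y_i$ and durations $T_i$. By (3.2), the largest displacement within a cycle also has exponential tails.

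By the symmetries of the lattice, $EY_1=0$, $EY_1T_1=0$, and $Y_1$ has covariance $vI$ for some $v$. Prescribing the marks at depths in $[0,1)$ shows that $P(Y_1\neq0)>0$, so $v>0$. Define $\sigma^2=v/ET_1$.

To pass from cycles to depth we apply strong approximation twice, as in [16]. Let $\tilde T_i$ be copies of the $T_i$, independent of a Brownian motion $B$. Let $\tilde Y_i$ be the increments of $\sigma B$ over consecutive intervals of lengths $\tilde T_i$. The vectors $(Y_i,T_i)$ and $(\tilde Y_i,\tilde T_i)$ have exponential moments, and they have the same mean and covariance.

Use (F3) to couple both sequences of partial sums to the same Gaussian walk. Off a negligible event, they then differ by at most $h$ for $\ell^4$ steps. Off another negligible event, all these cycles have duration and diameter at most $h$, and $B$ moves by at most $h$ in any relevant time interval of length $2h$. Hence $\max_{n\le\ell^4}|X^0_n-\sigma B_n|\le Ch$.

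To obtain independence from $\mathcal F_{2h}$, first apply Lemma 3.2 with $n=2h$. Off a negligible event, either the origin is vacant, or $T\le3h$ and the lineage moves $O(h)$ by depth $T$. The continuation from depth $T$, recentered, is independent of $\mathcal F_{2h}$ and $T$. Couple it to a Brownian motion as above, and precede this Brownian motion by an independent piece of duration $T$. If the origin is vacant, use an independent Brownian motion. The total error is $O(h)$, which proves (P2). ∎

**Lemma 3.3.** *For $n\ge2$,*
$$P\big(X^0_n\ne X^z_n\mid(0,0),(z,0)\text{ occupied}\big)\le C\,\frac{\log(2+|z|)}{\log n}.$$

*Proof.* Apply Lemma 3.2 repeatedly to the pair, starting each procedure one unit of depth after the previous one ended. Let $W_j$ be the difference of the two positions after $j$ cycles. This is a Markov chain on $\mathbb Z^2$, absorbed at 0. Its steps and cycle durations have exponential moments, uniformly in the current state.

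Let $\mu$ be the law of a step when the two lineages use independent copies of the noise. It does not depend on $z$, it is invariant under the symmetries of the lattice, and it is not concentrated at 0. Thus $\mu$ has vanishing first and third moments, and covariance $wI$ with $w>0$.

We claim that the law of a step from $z$ is within $Ce^{-c|z|}$ of $\mu$ in total variation. Let $u=\lfloor|z|/(10R_0)\rfloor$. The boxes $\Lambda_{2R_0u}$ and $z+\Lambda_{2R_0u}$ are disjoint. Outside an event of probability $Ce^{-c|z|}$:

- the procedure stops by depth $u$;
- dual paths from the two sites stay in their boxes up to depth $2u$;
- every point in the boxes at an integer depth at most $u$ with $\zeta\ge u$ has $\zeta=\infty$.

The outcome is then a function of the noise in the two boxes, and it is the same function for common and for independent noise. The conditioning events have probability at least $\rho^2$, so the claim follows.

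Also $P_z(W_1=0)>0$ for every $z$. To see this, fix a self-avoiding lattice path from 0 to $z$. During the last unit of time, require a death at each of its sites other than 0, followed by successive arrows along it, and no other marks at its sites. Both candidates are then $(0,1)$, which is occupied with probability $\rho$.

Let $f(z)=2+\log|z|-1/|z|$ for $z\neq0$, and $f(0)=0$. Taylor's formula, the claim and the exponential moments give, as $|z|\to\infty$,
$$E_zf(W_1)-f(z)=-\tfrac w2|z|^{-3}+O(|z|^{-4}),\qquad E_z|W_1|^2-|z|^2=2w+o(1).$$
On any finite set of nonzero states the drifts are bounded and the absorption probability is bounded below. So for $C_1$ large, at every $z\ne0$,

- $f(z)+C_11_{\{z\ne0\}}$ has drift at most 0;
- $|z|^2-C_11_{\{z\ne0\}}$ has drift at least $w$.

Let $b=n^{1/4}$. We may assume that $b$ is large and $|z|<b$. Let $\kappa$ be the first $j$ with $W_j=0$ or $|W_j|\ge b$. The first drift bound gives
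$$P_z(|W_\kappa|\ge b)\le C\log(2+|z|)/\log b .$$
The second, after separating out steps longer than $b$, gives
$$wE(\kappa\wedge j)\le E|W_{\kappa\wedge j}|^2+C_1\le4b^2+C_1+Ce^{-cb}E(\kappa\wedge j).$$
Hence $E\kappa\le Cb^2$, and the depth reached after $\kappa$ cycles has mean at most $Cb^2$. It exceeds $n$ with probability at most $Cn^{-1/2}$. This proves the lemma. ∎

*Proof of (P3).* Apply Lemma 3.2 to $x,y$ with starting depth $2h$. Off a negligible event, if both sites are occupied then $T\le3h$ and $|X^x_T-X^y_T|\le Cr$. Condition on the noise up to depth $T$, which determines $E$, and apply Lemma 3.3 to the remaining depth, which is at least $\ell^{1/4}/2$. ∎

In the stepping stone model there are no vacant sites, and a lineage up to depth $n$ is $\mathcal F_n$-measurable. Condition (P1) is immediate. The proofs of (P2), Lemma 3.3 and (P3) apply with $T=n$ in place of Lemma 3.2.

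## 4. Proof of Theorem 1.2

We take $m=0$ to simplify the notation, write $\mathcal G=\mathcal G_0$ and $Z^x=Z^{x,0}$, and put
$$r=h^{3a+3},\qquad d=h^{6a+7}.$$

We first define a *pruning rule*. Go through $A$ in lexicographic order. If a site is within distance $d$ of a site already kept, remove it at time 0 and *attach* it to the first such site. Otherwise keep it. Let $x_1,\dots,x_k$ be the sites kept.

Now take paths $z^1,\dots,z^k$ started from these sites and indexed by the multiples of $h$ up to $3\ell^3$. At each time $u$, remove without attachment any path that has reached $\partial$. Then go through the pairs $i<j$ in lexicographic order. If both paths are still present and $|z^i_u-z^j_u|\le r$, remove $j$ and attach it to $i$. The *record* of the pruning is the collection of paths, each stopped at its removal.

**Step 1: Independent chains.** *Given $\mathcal G$, the record of $(Z^{x_j})_{j\le k}$ has the same law as the record of conditionally independent copies of these chains.*

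Fix a possible record, with stopped paths $(z^j_u)_{u\le u_j}$. The rule examines only paths that are present. So this record occurs exactly when all the events
$$E_j=\{Z^{x_j}_u=z^j_u\text{ for }u\le u_j\}$$
occur. The event $E_j$ depends only on the noise in the deterministic boxes
$$(z^j_u+\Lambda_{Rh})\times[u,u+2h),\qquad u<u_j .$$

Suppose the boxes for $(i,u)$ and $(j,u')$ overlap in depth, where $i\ne j$ and $u\le u'$. Then $u'\le u+h$, and both paths survive the pruning at time $u$. Therefore $|z^i_u-z^j_{u'}|>r-2Rh$, and the boxes are disjoint for large $\ell$. The events $E_j$ are thus independent given $\mathcal G$, which proves the assertion.

**Step 2: Brownian motions.** Use Lemma 2.1(b) to couple the independent copies with paths $b^j_u=x_j+\sigma B^j_u$, where, given $\mathcal G$, the $B^j$ are independent standard Brownian motions. Sum the error bounds over all possible starting sites, and recall that $A$ is admissible. Off a negligible event, each copy stays within $h^2$ of its Brownian path.

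We show that errors of this size rarely affect the pruning. Let $\theta^\pm_{ij}$ be the first multiple of $h$ at which $|b^i-b^j|\le r\pm2h^2$. Let $\mathcal S$ be the event that, for every pair with $\theta^+_{ij}\le2\ell^3$:

1. $\theta^-_{ij}-\theta^+_{ij}\le2r^2h$;
2. no third path $b^l$ comes within $2r$ of $b^i$ or $b^j$ during $[\theta^+_{ij},\theta^-_{ij}]$.

From distance at most $r+2h^2$, the difference $b^i-b^j$ enters the disc of radius $r-3h^2$ before leaving the disc of radius $2r$ with probability $1-O(h^2/r)$. Off a negligible event, one of these happens within time $r^2h$, and the difference moves less than $h^2$ before the next multiple of $h$. So requirement 1 fails for a given pair with probability $O(h^2/r)$.

Off a negligible event, $\theta^+_{ij}\ge d^2/h^2$, and no path moves more than $rh^2$ in a time interval of length $2r^2h$. If requirement 1 holds and requirement 2 fails, some $b^l$ is then within $3rh^2$ of $b^i$ at time $\theta^+_{ij}$. The path $b^l$ is independent of $(b^i,b^j)$, and its density at times after $d^2/h^2$ is at most $Ch^2/d^2$. This has probability $O(h^6r^2/d^2)$. Summing over pairs and triples gives
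$$P(\mathcal S^c\mid\mathcal G)\le Ch^{3a}\Big(\frac{h^2}r+\frac{h^6r^2}{d^2}\Big)\le\frac Ch.\tag{4.1}$$

Consider any family of paths within $h^2$ of the $b^j$. The pair $(i,j)$ first comes within distance $r$ at a time in $[\theta^+_{ij},\theta^-_{ij}]$. It produces an attachment then, if both paths are present, and never afterward. On $\mathcal S$, these intervals are disjoint for pairs that share an index. By induction in the order of the $\theta^+_{ij}$, all such families make the same attachments among pairs with $\theta^+_{ij}\le2\ell^3$. The times of these attachments differ by at most $2r^2h\le s$.

By Proposition 1.1, Steps 1 and 2 also apply to the coalescing random walks started from $A$, with noise independent of $\mathcal G$. Given $\mathcal G$, we join the two constructions through their Brownian motions. We then sample each noise from its conditional law given its record. This defines the coupling.

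**Step 3: Failed attachments.** Return to the chains $Z^x$, $x\in A$, driven by the common noise. Say that an attachment of $y$ to $x$ at time $u$ *fails* if $Z^x_{u+s}$ and $Z^y_{u+s}$ are distinct sites. Let $\beta_0$ be the number of failed attachments.

The event that $y$ is attached to $x$ at time $u$, with prescribed positions of the two chains, belongs to $\mathcal G_u$. The positions are at distance at most $d$, and $\log d=O(\log\log\ell)$. Apply Lemma 2.1(c) and sum over the polynomially many choices. There are at most $|A|$ attachments, so up to a negligible error
$$E\beta_0\le C\delta E|A|.\tag{4.2}$$
The same bound holds for the number $\beta_0'$ of failed attachments of the walks.

Put $\beta=\beta_0+\beta_0'$ if $\mathcal S$ occurs and none of the negligible exceptions above, or in Lemma 2.1(a), occurs. Otherwise put $\beta=|A|$, in which case there is nothing to prove. The bound on $E\beta$ follows from (4.1) and (4.2).

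**Step 4: Comparison of the trees.** Let $\tilde N_u$ be the number of chains present after the pruning at time $u$. These chains are at distinct sites, so $N_u(A)\ge\tilde N_u$.

The attachments made by time $u$ form a forest on $A$ with $\tilde N_u$ components. Deleting the failed attachments adds at most $\beta_0$ components, and each resulting component has a single ancestor at depth $u+s$. Thus
$$\tilde N_u\le N_u(A),\qquad N_{u+s}(A)\le\tilde N_u+\beta_0 .$$
The same inequalities hold for the walks, whose attachments are the same up to time shifts of at most $s$. Since $s+h=o(\sqrt\ell)$, we obtain (1.2).

Suppose $\beta=0$, and let $\tilde\tau(x,y)$ be the time at which $x$ and $y$ become connected in the forest. Then $\tau(x,y)\le\tilde\tau(x,y)+s$.

Conversely, suppose that $\tau(x,y)\le u<\tilde\tau(x,y)$ for a multiple $u$ of $h$. The components of $x$ and $y$ at time $u$ each contain one chain that is still present. These two chains coincide at depth $u+s$, so one of them is removed by then. There are at most $|A|$ removals, and hence
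$$\tilde\tau(x,y)\le\tau(x,y)+h+|A|s .$$
The same bounds hold for the walks, and the two connection times differ by at most $s$. Since $h^as=o(\sqrt\ell)$, this proves (1.3). ∎

## 5. Proof of Theorem 1.3

*Proof of (a).* By (P1), occupation of the sites agrees, off a negligible event, with a field that is independent beyond distance $O(h)$ and has mean $\rho+o(1)$. Chebyshev's inequality shows that the population size is $(\rho+o(1))L^2$ in probability. Hence the sample is separated with probability tending to 1. Since $\sqrt L=o(t_L)$, Theorem 1.2 reduces (a) to the same statement for coalescing walks started from a separated set.

That statement follows from (F2). In time $\varepsilon t_L$, a given pair merges with probability $\varepsilon+O(\varepsilon^2)+o(1)$, and two or more mergers occur with probability $O(\varepsilon^2)+o(1)$. Since $\varepsilon t_L\gg L^2$, the difference of two independent walks is then asymptotically uniform. So the surviving walks are again separated with probability $1-o(1)$. Apply the Markov property at multiples of $\varepsilon t_L$, and let $L\to\infty$ and then $\varepsilon\downarrow0$. ∎

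*Proof of (b).* We begin with a crude bound for the walks. By time $L^2/h^2$, a walk has moved more than $L/8$ only with negligible probability. At that time, the density of coalescing walks on the torus therefore differs negligibly from the density on $\mathbb Z^2$. By (F1), for large $L$,
$$EN'_n(\mathbb T_L)\le h^3,\qquad n\ge L^2/2 .\tag{5.1}$$

Let $m\le L^3$ be a positive multiple of $h$. By Lemma 2.1(a), the set of ancestors at depth $m$ agrees, off a negligible event, with an $\mathcal F_{m+h}$-measurable set. Divide this set into at most $1+N_m/h^4$ groups, each of size at most $h^4$. Each group is admissible at depth $m$, with $a=4$.

Apply (1.2) to each group with $n=h\lceil L^2/h\rceil$, and add the expectations. By (5.1), for large $L$,
$$EN_{m+n}\le\Big(1+\frac{EN_m}{h^4}\Big)h^3+C\delta EN_m+1\le2h^3+h^{-1/3}EN_m .$$
Start from $N_h\le L^2$ and iterate $\lceil6\log L/\log h\rceil$ times. We reach a depth $m=o(t_L)$ at which $EN_m\le3h^3$.

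From here on, one group suffices. Fix $\varepsilon>0$, and take steps whose length $n\sim\varepsilon t_L$ is a multiple of $h$. Suppose that $N_m/h^{j/3}$ is tight, where $1\le j\le9$. Apply (1.2) to the set of ancestors, replacing it by the empty set when it has more than $Kh^{j/3}$ elements, and let $K$ be large. The variable $N'_{n-\sqrt L}(\mathbb T_L)$ is tight by (F2), and $\delta\le h^{-1/3}$. Hence $N_{m+n}/h^{(j-1)/3}$ is tight.

After nine steps, the number of ancestors is tight. In one further application of Theorem 1.2, we then have $\beta=0$ with probability tending to 1. For $u>10\varepsilon$ it follows that
$$\limsup_{L\to\infty}P(N_{\lfloor ut_L\rfloor}>j)\le P(D_{u-10\varepsilon}>j).$$
Let $\varepsilon\downarrow0$.

On the other hand, $N_{\lfloor ut_L\rfloor}$ is at least the number of ancestors of a uniform sample of size $k$. By (a), the law of the latter converges to that of $D_u$ as $L\to\infty$ and then $k\to\infty$. Since both counts are integer valued, the probability that they differ tends to 0 in this iterated limit. The convergence of finite-dimensional distributions now follows from (a). ∎

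*Proof of (c).* Let $n\sim ut_L$ be a multiple of $h$. The number of types present at time $n+h$ has the law of $K$, the number of founders of $\xi^{n+h}$ with descendants at depth 0.

By (3.3), off a negligible event, $\xi^{n+h}$ has the same occupied set at depth $n$ as the population of part (b). It then has the same genealogy between depths 0 and $n$. In particular, $K\le N_n$.

If $K<N_{n+s}$, then two ancestors at depth $n$ have the same founder but different ancestors at depth $n+s$. By (3.2), they are within distance $O(h)$ of each other, off a negligible event. The number of pairs of ancestors is tight by (b), so Lemma 2.1(c) shows that this has probability tending to 0.

Both $N_n$ and $N_{n+s}$ converge in law to $D_u$, by (b) and monotonicity. Therefore $P(K\le1)\to P(D_u=1)=P(\Theta\le u)$. ∎

## 6. Proof of Theorem 1.4

Take $\ell=t$ and $a=6$. Put $P_n=P(\nu_n>0)$ and $\Gamma=\Lambda_{\sqrt t\,h^2}$. For $0<q\le1$, keep each occupied site at depth 0 independently with probability $q$, and let $A_q$ be the set of kept sites in $\Gamma$. A given site at depth $n$ is the ancestor of some kept site of $\mathbb Z^2$ with probability
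$$\gamma_n(q)=E\big[1-(1-q)^{\nu_n}\big],\qquad\gamma_n(1)=P_n .$$

By (P2), a lineage moves more than $\sqrt t\,h$ by depth $2t$ only with negligible probability. By translation invariance, the same bound applies to the expected number of descendants of a given site that lie farther than $\sqrt t\,h$ from it. Comparing $\Gamma$ with the boxes of radii $\sqrt t(h^2\pm h)$, we obtain, up to a negligible error,
$$EN_n(A_q)=\big(1+O(1/h)\big)|\Gamma|\gamma_n(q),\qquad n\le2t.\tag{6.1}$$
The corresponding formula holds for the walks, also with $\Gamma$ replaced by $\Gamma^+=\Lambda_{\sqrt t(h^2+h)}$.

*The upper bound.* Fix $0<\varepsilon<1$, and let $m\sim\varepsilon t$ be a multiple of $h$. Off a negligible event, the ancestors at depth $m$ of $A_1$ lie in $\Gamma^+$. Divide them into admissible groups of size at most $h^6$, as in Section 5. By (F1),
$$Q:=EN'_{t-m-\sqrt t}(\Gamma^+)=(1+o(1))|\Gamma|\frac{p_t}{1-\varepsilon}=O(h^5).$$
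Applying (1.2) to each group gives, up to a negligible error,
$$EN_t(A_1)\le Q+\Big(\frac Q{h^6}+C\delta\Big)EN_m(A_1).$$
By (6.1),
$$P_t\le(1+o(1))\frac{p_t}{1-\varepsilon}+o(1)P_m .\tag{6.2}$$

First take $\varepsilon=1/2$. Since $p_m/p_t$ is bounded, (6.2) shows by induction that $P_t/p_t$ is bounded. For any fixed $\varepsilon$, the last term of (6.2) is therefore $o(p_t)$. Letting $\varepsilon\downarrow0$, we obtain
$$\limsup_{t\to\infty}P_t/p_t\le1.\tag{6.3}$$

*The lower bound and the limit law.* Fix $K>0$ and let $q=Kp_t/\rho$. Then $E|A_q|=K|\Gamma|p_t=O(h^5)$, so $A_q$ agrees with an admissible set off a negligible event. By (1.2),
$$EN'_{t+\sqrt t}(A_q)-o(|\Gamma|p_t)\le EN_t(A_q)\le EN'_{t-\sqrt t}(A_q)+o(|\Gamma|p_t).\tag{6.4}$$

We can generate $A_q$ by first selecting each site of $\Gamma$ with probability $q$, and then discarding the vacant ones. The probability that two selected sites are within distance $4Rh$ is $O(|\Gamma|q^2h^2)=O(t^{-1/2})$. When there is no such pair, (P1) shows that their occupation variables are independent, up to a negligible error.

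Thus $A_q$ is within total variation distance $O(t^{-1/2})$ of a Bernoulli subset of $\Gamma$ with density $\rho q=Kp_t$. Both sets have at most $h^6$ elements off a negligible event. So we may substitute the Bernoulli set in the outer terms of (6.4).

By (6.1) for the walks and (F1), both outer terms equal $(1+o(1))|\Gamma|p_tK/(1+K)$. Applying (6.1) to the middle term gives
$$\frac1{p_t}E\Big[1-\big(1-Kp_t/\rho\big)^{\nu_t}\Big]\longrightarrow\frac K{1+K}.\tag{6.5}$$

The left side is at most $P_t/p_t$. Letting $K\to\infty$ and using (6.3), we find that $P_t\sim p_t$. Division by $\rho$ gives the first assertion of the theorem. Now (6.5) becomes
$$E\Big[\big(1-Kp_t/\rho\big)^{\nu_t}\,\Big|\,\nu_t>0\Big]\longrightarrow\frac1{1+K},\qquad K>0 .$$
Since $p_t\to0$, the conditional Laplace transform of $p_t\nu_t/\rho$ converges to that of an exponential variable with mean 1. ∎
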